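\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.18in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\offint}{\iint_{x\ne y}}
\title[Strong approximation of the Coulomb gas]
{Strong approximation of the two-dimensional Coulomb gas by the
Gaussian free field: the optimal rate at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

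\begin{document}
\begin{abstract}
We couple the logarithmic potential of the two-dimensional Coulomb gas
of $N$ particles, at any fixed temperature, with a Gaussian free field.
After smoothing at the interparticle distance, the two fields differ by
$O(1)$ at each bulk point and by $O(\sqrt{\log N\log\log N})$ uniformly
in the bulk. No coupling has a uniform error of smaller order.
This is a Koml\'os--Major--Tusn\'ady theorem for the Coulomb gas.
The proof runs the stationary Langevin dynamics and converts the noise
carried by the particles into white noise through a weighted Haar basis.
The nonlinear part of the drift is a shear stress, which we bound by
giving the particles in a slightly eccentric ellipse a quarter turn.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix $\beta>0$. The two-dimensional Coulomb gas, or one-component plasma,
is the random configuration $X=(x_1,\dots,x_N)\in(\R^2)^N$ with density
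proportional to $e^{-\beta H}$, where
\[
 H(X)=-\sum_{i<j}\log|x_i-x_j|+\frac\pi2\sum_{i=1}^N|x_i|^2 .
\]
In these units the particles fill the centered disc $\Sigma$ of area $N$
with density one. We denote its radius by $\varrho_N=\sqrt{N/\pi}$ and put
\[
 \mu=\sum_{i=1}^N\delta_{x_i},\qquad \nu=\mu-\one_\Sigma\,dx,\qquad
 U(z)=\int\log|z-x|\,\nu(dx).
\]
For $\beta=2$ the particles are the rescaled eigenvalues of a complex
Ginibre matrix, and the potential $U$ is its centered log-characteristic
polynomial.

Let $\Phi$ be the centered Gaussian field on $\Sigma$ with covariance
\begin{equation}\label{eq:gff}
 \E\,\Phi(x)\Phi(y)=\frac1\beta\log\frac{\varrho_N}{|x-y|}.
\end{equation}
It is the whole-plane Gaussian free field, normalized to have average zero
on $\partial\Sigma$. The central limit theorems
of~\cite{RV,BBNY,LS,Serfaty} say that a smooth linear statistic of the gas
has asymptotically the law predicted by $\Phi$. They leave open whether
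$U$ and $\Phi$ can be realized on one probability space so that they are
close at all points and all scales at once. For sums of independent random
variables, the sharp answer to this question is the theorem of Koml\'os,
Major and Tusn\'ady~\cite{KMT}. We give the sharp answer for the bulk of
the Coulomb gas.

Neither field is bounded, so both have to be smoothed. Fix a smooth radial
probability density $\chi$ supported in the unit disc, and set
\[
 \chi_\ell=\ell^{-2}\chi(\cdot/\ell),\qquad
 U_\ell=U*\chi_\ell,\qquad \Phi_\ell=\Phi*\chi_\ell .
\]
The scale $\ell=1$ is the interparticle distance. Fix also $0<\delta<1$,
and let $\Omega=(1-\delta)\Sigma$ be the bulk. Constants $c,C$ depend only
on $\beta,\delta,\chi$, and $N$ is always sufficiently large in terms of
these data.

\begin{theorem}[Optimal strong approximation at every temperature]
\label{thm:main}
Let $\beta>0$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
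\item There is a coupling of $X$ and $\Phi$ such that
\[
 \E\sup_{\Omega}|U_1-\Phi_1|\le C\sqrt{\log N\log\log N},
 \qquad
 \sup_{z\in\Omega}\E\,e^{c|U_1(z)-\Phi_1(z)|}\le C .
\]
\item For every $a<(8\beta)^{-1/2}$ and every sequence of couplings,
\[
 \mathbb P\Bigl(\sup_\Omega|U_1-\Phi_1|\ge a\sqrt{\log N\log\log N}\Bigr)
 \longrightarrow1 .
\]
\end{enumerate}
\end{theorem}

For comparison, $\Phi_1$ has size $\sqrt{\log N}$ at a typical point and
size $\log N$ at its maximum. The error decays polynomially when the
smoothing scale grows. To state this, let $L$ be the largest power of two
not exceeding $10^{-6}\delta\varrho_N$. Write $\|\cdot\|_p$ for the norm
of $L^p(\mathbb P)$ and $B(z,r)$ for a closed disc. Let $\cT(z,\ell)$ be
the set of smooth functions $f$ supported in $B(z,\ell)$ with
$\ell^j|\nabla^jf|\le1$ for $0\le j\le14$.

\begin{theorem}[One coupling for all scales]\label{thm:scales}
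The coupling in Theorem~\ref{thm:main}(i) can be chosen so that the
following hold for all $p\ge2$ and $1\le\ell\le L$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item If $\operatorname{dist}(z,\Omega)\le L$ and $f\in\cT(z,\ell)$, then
\[
 \Bigl\|\nu(f)-\frac1{2\pi}\Phi(\Delta f)\Bigr\|_p\le Cp^2\ell^{-1/5}.
\]
\item The macroscopic function $h=U_L-\Phi_L$ satisfies
$\|\sup_\Omega(|h|+L|\nabla h|)\|_p\le Cp$, and
\[
 \Bigl\|\sup_\Omega|U_\ell-\Phi_\ell-h|\Bigr\|_p
 \le C(p+\log N)^2\ell^{-1/5}.
\]
\end{enumerate}
\end{theorem}

Above a polylogarithmic scale the last error tends to zero, so Gaussian
results can be transferred directly. We give three examples.

\begin{corollary}[Extreme values]\label{cor:extremes}
Let $\ell=\ell_N\ge(\log N)^{11}$, and suppose that
$n=\varrho_N/\ell\to\infty$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For a fixed smooth $f$ supported in the unit disc, in probability,
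\[
 \frac1{\sqrt{\log n}}\max_{z\in\Omega}
 \nu\Bigl(f\Bigl(\frac{\cdot-z}\ell\Bigr)\Bigr)
 \longrightarrow\Bigl(\frac2{\pi\beta}\int|\nabla f|^2\Bigr)^{1/2}.
\]
\item The variables
$\sqrt\beta\max_\Omega U_\ell-2\log n+\frac34\log\log n$ are tight.
\item Without smoothing,
$\sqrt\beta\max_\Omega U=\log N+O_{\mathbb P}(\sqrt{\log N\log\log N})$.
\end{enumerate}
\end{corollary}

\subsection{Gaussian fluctuations and strong approximation}
Rider and Vir\'ag~\cite{RV} identified the free field in the Ginibre
ensemble, and Ameur, Hedenmalm and Makarov~\cite{AHM} treated normal
matrix models. The central limit theorem for all $\beta$ is due to
Bauerschmidt, Bourgade, Nikula and Yau~\cite{BBNY} and to Lebl\'e and
Serfaty~\cite{LS}. Armstrong and Serfaty~\cite{AS} proved local laws down
to the interparticle distance. With these, Serfaty~\cite{Serfaty} bounded
smooth linear statistics at all scales and obtained a quantitative central
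limit theorem at every diverging scale. We take the local laws and the
upper bounds on fluctuations as inputs. We do not use the central limit
theorems.

Finer properties of $U$ have been derived one at a time from its
exponential moments. Lambert~\cite{Lambert} found the leading order of the
maximum for $\beta=2$. Lambert, Lebl\'e and Zeitouni~\cite{LLZ} did so for
all $\beta$, with error $o(\log N)$, and Peilen~\cite{Peilen} allowed
general confinement. The $\log\log N$ correction is posed as an open
problem in~\cite{LLZ}. Corollary~\ref{cor:extremes} gives the corresponding
correction after polylogarithmic smoothing, but not for $U$ itself.
For random matrices, convergence to multiplicative chaos is known without
smoothing; see Cipolloni and Landon~\cite{CL} and the references there.

The closest coupling results concern other models. Lambert and
Paquette~\cite{LP} coupled the characteristic polynomial of the
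one-dimensional Gaussian $\beta$-ensemble with a Gaussian field, using the
independent entries of a tridiagonal matrix model. Bauerschmidt and
Hofstetter~\cite{BH} coupled the sine-Gordon field with the free field
along the Polchinski flow. To our knowledge, no comparable coupling was
known for the planar Coulomb gas, even at $\beta=2$. Boursier and
Lebl\'e~\cite{BL} recently proved that the gas has a fluid phase. Our
argument needs no information about the phase and no decay of correlations.

Two ingredients of the proof come from earlier work. Linear statistics
were treated as approximate eigenfunctions of the Langevin generator by
Lambert, Ledoux and Webb~\cite{LLW}, in one dimension. The underlying
identity is the Ward identity, or loop equation, of~\cite{AHM,BBNY}.
To compare two noises we use the weighted Haar factor of
Han~\cite[Lemma~3.1]{Han}, which is built from an unbalanced Haar basis of
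the kind studied in~\cite{GS}. Han estimates this factor, in terms of the
signed difference of the variances, for densities on the circle that are
bounded above and below. We need it for an atomic measure in the plane,
and we prove the required estimate in Section~\ref{sec:haar}.

The nonlinear term in the Ward identity is called the anisotropy.
In~\cite{BBNY,LS,Serfaty} its smallness is deduced from expansions of the
free energy. Section~\ref{sec:anisotropy} gives a direct proof by one
random move of the particles. Local moves of other kinds appear in the
work of Thoma~\cite{Thoma} and Lebl\'e~\cite{Leble}.

\subsection{Beyond the bulk of the quadratic model}
Our results do not cover the edge of $\Sigma$, where the a priori estimates
that we use are not available. We also treat only quadratic confinement.
The constant background density is used in Lemma~\ref{lem:relax} and in
the area-preserving move of Section~\ref{sec:turn}. The order of the error
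in Theorem~\ref{thm:main} is optimal, but we do not determine the best
constant. We make no claim of optimality for the exponents in
Theorem~\ref{thm:scales}.

\subsection{Main ideas of the proof}
\subsubsection{All scales relax at the same rate}
Under the stationary Langevin dynamics, a linear statistic satisfies
\[
 d\nu_t(f)=\bigl[-2\pi\nu_t(f)+\cA_t(f)\bigr]dt
 +\sqrt{2/\beta}\sum_i\nabla f(x_i)\cdot dB_i ,
\]
where $\cA$ is the anisotropy. The rate $2\pi$ does not depend on the scale
of $f$. If $\cA$ vanished and the noise were white in space, the stationary
solution would be the free field. We therefore define $\Phi$ as that
solution, driven by a white noise built from the $B_i$.

\subsubsection{Replacing the particle noise by white noise}
The particle noise has variance measure $\mu$, which is singular with
respect to area. However, the two measures give nearly the same mass to
each large rectangle. We expand the particle noise in the Haar basis of
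$\mu$ and use the same coefficients in the ordinary Haar basis. The result
is an exact white noise. At scale $\ell$ the relative error is $\ell^{-1}$,
up to logarithms.

\subsubsection{Why the shear stress is small}
Up to small errors, $\cA(f)$ is the local shear stress of the configuration
integrated against $\nabla^2f$. To bound the stress in a disc, take an
ellipse close to the disc and the area-preserving linear map that turns
the ellipse a quarter of the way around itself. This map is a rotation
composed with a small shear. Applying it to the particles inside changes
their energy by the shear times the total stress, plus a cost from the
boundary. The move preserves Lebesgue measure, so it is unlikely to lower
the energy by much. Using both signs of the shear bounds the stress.

\subsubsection{From one scale to the supremum}
For a moment of order $p$, these estimates handle all scales above
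$p^{10}$. Below that scale, each field separately has increments of size
$\sqrt{p\log p}$. The choice $p=\log N$ gives the upper bound. The lower
bound comes from the constraint $\Delta U\ge-2\pi$, which prevents $U$ from
following the sharpest peaks of $\Phi$.

\section{A priori bounds and the relaxation identity}\label{sec:framework}
\subsection{Scales, cutoffs and local norms}
A dyadic number is an element of $\{1,2,4,\dots\}$. Throughout, $p\ge2$.
Let $\Omega_k$ be the set of points within distance $kL$ of $\Omega$.
A \emph{bulk disc} has its center in $\Omega_{10^4}$ and its radius in
$[1,10^4L]$. It lies at distance at least $\delta\varrho_N/2$ from
$\partial\Sigma$. All discs in which we estimate the gas are bulk discs.

Fix a smooth radial $\eta$ with
$\one_{B(0,1/2)}\le\eta\le\one_{B(0,1)}$, and put
\[
 \eta_s=\eta(\cdot/s),\qquad g_s=\chi_s*\log|\cdot|=\log s+g_1(\cdot/s).
\]
Then $U_s=g_s*\nu$, and $g_s\ge\log|\cdot|$ with equality outside $B(0,s)$.
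For $s/2\le s'\le s$ and every multi-index $\alpha$,
\begin{equation}\label{eq:block}
 s^{|\alpha|}\partial^\alpha(g_{s'}-g_s)(z-\cdot)\in C_\alpha\cT(z,s).
\end{equation}
The \emph{chain from $\ell$ to $L$} consists of $\ell$ followed by the
dyadic numbers in $(\ell,L]$.

For a finite signed measure $\lambda$, define
\[
 |\varphi|_r=\max_{0\le j\le6}r^j\sup|\nabla^j\varphi|,\qquad
 [\lambda]_{u,r}=\sup\bigl\{|\lambda(\varphi)|:
 \operatorname{supp}\varphi\subset B(u,r),\ |\varphi|_r\le1\bigr\}.
\]
Testing $\mu$ against $\eta_{2r}(\cdot-u)$ gives
\begin{equation}\label{eq:mass}
 |\nu|(B(u,r))\le C\bigl(r^2+[\nu]_{u,2r}\bigr).
\end{equation}
For $z\in\Omega_2$ and $1\le\ell\le L$, our pathwise estimates are
expressed through
\begin{align*}
 G(z,\ell)&=\max_{1\le j\le7}\ell^j\sup_{B(z,4\ell)}|\nabla^jU_\ell|,\\
 K(z,\ell)&=1+G(z,\ell)+\sup\bigl\{[\nu]_{u,r}:
      |u-z|\le10^3\ell,\ 1\le r\le10^3\ell\bigr\}.
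\end{align*}

\subsection{Three known estimates}
Put $\mathsf r_i=\frac14\min(1,\min_{j\ne i}|x_i-x_j|)$. The truncated
electric field and the local energy are
\[
 F(x)=\nabla U(x)-\sum_i\frac{x-x_i}{|x-x_i|^2}
       \one_{\{|x-x_i|\le\mathsf r_i\}},\qquad
 \cE(u,r)=\int_{B(u,r)}(1+|F|^2).
\]
Thus $\operatorname{div}F=2\pi(\widetilde\mu-\one_\Sigma)$, where
$\widetilde\mu$ spreads the $i$th charge uniformly over
$\partial B(x_i,\mathsf r_i)$.

\begin{proposition}[Local laws and fluctuation bounds]\label{prop:inputs}
Let $B(u,r)$ be a bulk disc.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\E e^{c\cE(u,r)}\le e^{Cr^2}$. In particular
$\|\cE(u,r)\|_p\le C(r^2+p)$.
\item If $\varphi$ is supported in $B(u,r)$ and $r^j|\nabla^j\varphi|\le1$
for $0\le j\le3$, then $\E e^{c|\nu(\varphi)|}\le C$.
\item If $|\xi(x)|\le\log(e+|x|)$ and $|\nabla^j\xi|\le1$ on $\R^2$ for
$1\le j\le3$, then $\E e^{c|\nu(\xi(\cdot/\varrho_N))|}\le C$.
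\end{enumerate}
\end{proposition}

Part (i) is the local law of~\cite[Theorem~1]{AS}, written for the
truncated field as in~\cite[Section~2.2]{LLZ}. Part (ii) is
\cite[Corollary~2.1]{Serfaty}. That result centers by the thermal
equilibrium measure. Its density is $1+O(N^{-1})$ on bulk discs
\cite[Section~2.1]{Serfaty}, so the two centerings differ by $O(1)$.
Both results assume that $r$ exceeds a constant depending on $\beta$;
smaller radii are covered by enlarging the disc. Part (iii) follows from
\cite[Proposition~1]{Peilen}, with the parameter $t$ there of order
$\pm1/N$.

\begin{lemma}[Local control of the charge]\label{lem:local}
Let $z\in\Omega_2$ and $1\le\ell\le L$.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\|K(z,\ell)\|_p\le Cp\log(2\ell)$ and
$\|\sup_\Omega(|U_L|+L|\nabla U_L|)\|_p\le Cp$.
\item $G(z,\ell)\le C\cE(z,20\ell)^{1/2}$. If $r\ge1$ and $B(u,4r)$ is a
bulk disc, then
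\[
 [\nu]_{u,r}+\frac1r\mu(B(u,r))+\frac1r\int_{B(u,r)}|\nabla U|
 \le C\cE(u,4r)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
\emph{Moment bounds.}
Let $\varphi$ be admissible in $[\nu]_{u,r}$. Expand it in a Fourier series
on the square of side $4r$ centered at $u$, and multiply the series by
$\eta_{2r}(\cdot-u)$. The coefficient of index $k\in\mathbb Z^2$ is
$O((1+|k|)^{-6})$, uniformly in $\varphi$. By
Proposition~\ref{prop:inputs}(ii), the $\nu$-integral of the localized
$k$th mode has $L^p$ norm at most $Cp(1+|k|)^3$. Summing over $k$ gives
$\|[\nu]_{u,r}\|_p\le Cp$.

We have $[\nu]_{u,r}\le C[\nu]_{u',r'}$, where $u'\in\mathbb Z^2$ is nearest
to $u$ and $r'\in[2r,4r)$ is dyadic. The supremum in $K(z,\ell)$ is
therefore controlled by a maximum of $C\ell^3$ such variables. Using
moments of order $p+\log(2\ell)$ bounds its $L^p$ norm by
$C(p+\log(2\ell))$.

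Since $\nu$ has total mass zero, $U_L(x)=\nu(g_L(x-\cdot)-\log\varrho_N)$.
Proposition~\ref{prop:inputs}(iii) gives
$\|\nabla^jU_L(x)\|_p\le CpL^{-j}$ for $0\le j\le9$ and $x\in\Sigma$.
Expand $U_\ell-U_L$ along the chain from $\ell$ to $L$. By
\eqref{eq:block} and Proposition~\ref{prop:inputs}(ii),
$\|\nabla^jU_\ell(x)\|_p\le Cp\ell^{-j}$ for $1\le j\le9$ and
$x\in B(z,4\ell)$. The Sobolev embedding $H^2\subset L^\infty$, rescaled to
$B(z,4\ell)$ and to $\Omega$, completes the proof of (i).

\emph{Energy bounds.}
Test $\operatorname{div}F$ against $\eta_{4r}(\cdot-u)$. This gives
\[
 \mu(B(u,r+\tfrac14))\le Cr^2+C\cE(u,4r)^{1/2}\le Cr\cE(u,4r)^{1/2}.
\]
Each particle contributes a field of $L^1$ norm at most $\pi/2$ to
$\nabla U-F$, supported within distance $1/4$ of the particle. The bound
on $\int|\nabla U|$ follows by Cauchy--Schwarz. The two remaining bounds
follow from it, because
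$2\pi\nu(\varphi)=-\int\nabla\varphi\cdot\nabla U$ and
$\nabla U_\ell=\chi_\ell*\nabla U$.
\end{proof}

\subsection{Bilinear forms and boundary layers}
For a kernel $\kappa(x,y)$, define its dyadic \emph{pieces} by
\[
 \kappa^{(1)}=\kappa\,\eta_1(x-y),\qquad
 \kappa^{(s)}=\kappa\,(\eta_s-\eta_{s/2})(x-y),\quad s=2,4,\dots.
\]
The pieces with $s\le w$ add up to $\kappa\,\eta_w(x-y)$. For $s\ge2$, the
piece $\kappa^{(s)}$ is supported where $s/4\le|x-y|\le s$.

\begin{lemma}[Pathwise estimates at one scale]\label{lem:det}
\leavevmode
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Let $\kappa$ be smooth, vanish for $|x-y|>s$, and satisfy
$s^j|\nabla^j\kappa|\le b$ for $0\le j\le12$. For finite signed measures
$\lambda,\lambda'$,
\[
 \Bigl|\iint\kappa\,d\lambda\,d\lambda'\Bigr|
 \le Cb\sum_u[\lambda]_{u,2s}[\lambda']_{u,2s}.
\]
The sum runs over the $u\in s\mathbb Z^2$ within distance $s$ of
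$\{x:\kappa(x,\cdot)\not\equiv0\}$.
\item Let $s$ be dyadic, and suppose that $|\nabla^j\kappa|\le b|x-y|^{-j}$
for $0<|x-y|\le s$ and $0\le j\le12$. With the same range of summation,
\[
 \Bigl|\offint\kappa^{(s)}\,d\nu\,d\nu\Bigr|
 \le Cb\sum_u\bigl(1+[\nu]_{u,4s}\bigr)^2.
\]
\item Let $P$ be a bounded convex set and $w\ge1$. Let $0\le\theta\le1$
agree with $\one_P$ outside the $2w$-neighborhood of $\partial P$. Assume
that $w=1$ or that $|\theta|_w\le C$. If $z\in\Omega_2$, $1\le\ell\le L$,
$|u-z|\le100\ell$ and $1\le s\le100\ell$, then
\[
 [\theta\nu]_{u,s}\le CK(z,\ell)(1+s/w).
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
For (i), use a smooth partition of unity in $x$ subordinate to the discs
$B(u,s)$, $u\in s\mathbb Z^2$. Each resulting kernel is supported in
$B(u,2s)^2$. Apply the definition of the local norm first in $y$ and then
in $x$. Part (ii) follows from (i) when $s\ge2$, and from \eqref{eq:mass}
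when $s=1$.

For (iii), let $\varphi$ be admissible in $[\theta\nu]_{u,s}$. If $s<w$,
then $|\theta\varphi|_s\le C$ and the claim follows. Otherwise let $t_*$ be
the largest of the numbers $w,2w,4w,\dots$ not exceeding $s$, and write
\[
 \theta=\one_P*\chi_{t_*}
 +\sum_{t=w,2w,\dots,t_*/2}\one_P*(\chi_t-\chi_{2t})
 +(\theta-\one_P*\chi_w).
\]
The first term contributes $CK(z,\ell)$. The term of index $t$ is smooth at
scale $t$ and is supported within distance $2t$ of $\partial P$. By
convexity, the part of this set in $B(u,s)$ meets at most $Cs/t$ discs
$B(u',t)$ with $u'\in t\mathbb Z^2$. A partition of unity bounds its
contribution by $CK(z,\ell)s/t$. The last term is treated in the same way
with $t=w$, using \eqref{eq:mass} if $w=1$. Now sum over $t$.
\end{proof}

\subsection{The relaxation identity and the two error terms}
Consider the Langevin dynamics
\[
 dx_i=-\nabla_iH(X)\,dt+\sqrt{2/\beta}\,dB_i,\qquad1\le i\le N,
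\]
with independent planar Brownian motions $B_i$. On configurations of
distinct points, $H$ is smooth and has compact sublevel sets. The generator
maps $H$ to $2\pi N/\beta-|\nabla H|^2$, which is bounded above. Hence
there is no collision or explosion, and the Gibbs measure is reversible;
see~\cite{BCF}. We use the stationary process indexed by $t\in\R$ and take
the gas to be its value at time zero. A subscript $t$ denotes evaluation
at time $t$. Put
\begin{gather*}
 dM_t(\psi)=\sum_i\psi(x_i(t))\cdot dB_i(t),\qquad
 k_f(x,y)=\frac{(\nabla f(x)-\nabla f(y))\cdot(x-y)}{|x-y|^2},\\
 \cA(f)=\frac12\offint k_f\,d\nu\,d\nu+\frac1\beta\nu(\Delta f).
\end{gather*}

\begin{lemma}[Relaxation identity]\label{lem:relax}
For every smooth $f$ supported in the interior of $\Sigma$,
\begin{equation}\label{eq:relax}
 \nu(f)=\int_{-\infty}^0e^{2\pi t}\cA_t(f)\,dt
 +\sqrt{2/\beta}\int_{-\infty}^0e^{2\pi t}\,dM_t(\nabla f).
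\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:relax}]
By It\^o's formula and symmetrization, the drift of $\nu_t(f)$ is
\[
 \frac1\beta\mu(\Delta f)+\frac12\offint k_f\,d\mu\,d\mu
 -\pi\mu(x\cdot\nabla f).
\]
Newton's theorem and $\Delta\log|\cdot|=2\pi\delta_0$ give
\[
 q(x):=\int_\Sigma k_f(x,y)\,dy=\pi x\cdot\nabla f(x)-2\pi f(x),
 \qquad\int_\Sigma q=-4\pi\int f.
\]
Expanding $\nu=\mu-\one_\Sigma\,dx$, we obtain
\[
 \frac12\offint k_f\,d\mu\,d\mu-\frac12\offint k_f\,d\nu\,d\nu
 =\mu(q)-\frac12\int_\Sigma q=\pi\mu(x\cdot\nabla f)-2\pi\nu(f).
\]
Also $\mu(\Delta f)=\nu(\Delta f)$, so the drift equals
$-2\pi\nu(f)+\cA(f)$. Integrate $d(e^{2\pi t}\nu_t(f))$ from $t_0$ to $0$.
Since $\nu_t(f)$ is bounded for fixed $N$, we may let $t_0\to-\infty$.
\end{proof}

We will use the Burkholder--Davis--Gundy inequality for continuous
martingales, whose constant is $O(\sqrt p)$~\cite{Davis}. If
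$d\langle Z\rangle_t=Q_t\,dt$ with $Q$ stationary, this inequality and
Minkowski's inequality give
\begin{equation}\label{eq:bdg}
 \Bigl\|\int_{-\infty}^0e^{2\pi t}\,dZ_t\Bigr\|_p
 \le C\sqrt p\,\|Q_0\|_{p/2}^{1/2}.
\end{equation}
Two tasks remain. Section~\ref{sec:haar} replaces $M$ in \eqref{eq:relax}
by a white noise, and Section~\ref{sec:anisotropy} shows that $\cA(f)$ is
small.

\section{Haar coupling of the particle noise}\label{sec:haar}
\subsection{Main result}
The white noise below is chosen once and serves all test functions.

\begin{proposition}[White-noise replacement]\label{prop:noise}
On an extension of the probability space there is a two-sided cylindrical
Brownian motion $W$ on $L^2(\R^2;\R^2)$ such that, for $z\in\Omega_1$,
$1\le\ell\le L$ and $f\in\cT(z,\ell)$,
\[
 \Bigl\|\int_{-\infty}^0e^{2\pi t}\,d(M_t-W_t)(\nabla f)\Bigr\|_p
 \le Cp^2\ell^{-1}\log^2(2\ell).
\]
\end{proposition}

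\subsection{Construction and proof}
Tile the plane by half-open squares of side $L$, and keep those that meet
$\Omega_2$. Halve each of them repeatedly, in alternating directions, until
unit squares are reached. We call all the resulting rectangles
\emph{cells}. The size of a cell $I$ is $|I|^{1/2}$.

\begin{definition}[Weighted Haar system]
Let $\sigma$ be a locally finite measure. To each initial square $I$ attach
the function $\sigma(I)^{-1/2}\one_I$. To each cell $I$ with halves
$I',I''$ attach the function
\[
 \sqrt{\frac{\sigma(I'')}{\sigma(I')\sigma(I)}}\,\one_{I'}
 -\sqrt{\frac{\sigma(I')}{\sigma(I'')\sigma(I)}}\,\one_{I''}.
\]
A function whose formula has a vanishing denominator is set equal to zero.
We denote this finite family by $(e_\iota^\sigma)_\iota$, and write
$e_\iota$ when $\sigma$ is Lebesgue measure.
\end{definition}

The function attached to a pair of halves has $\sigma$-mean zero and is
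constant on each half. Hence the nonzero $e^\sigma_\iota$ form an
orthonormal basis for the span of the indicators of the unit cells in
$L^2(\sigma)$. Let $\Pi^\sigma$ be the orthogonal projection onto this
span, and write $\Pi$ for Lebesgue measure.

\begin{proof}[Proof of Proposition~\ref{prop:noise}]
\emph{1. Define the white noise.}
Take an independent cylindrical Brownian motion $\widetilde W$ and further
independent planar Brownian motions $\widetilde b_\iota$. Following the
construction in~\cite[Lemma~3.1]{Han}, set
\[
 db_\iota=\sum_ie_\iota^{\mu_t}(x_i(t))\,dB_i
       +\one_{\{e_\iota^{\mu_t}=0\}}\,d\widetilde b_\iota .
\]
By orthonormality and L\'evy's characterization, the $b_\iota$ are
independent planar Brownian motions. They are independent of
$\widetilde W$. Therefore
\[
 dW(\psi)=\sum_\iota\Bigl(\int\psi e_\iota\Bigr)\cdot db_\iota
       +d\widetilde W(\psi-\Pi\psi)
\]
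defines a cylindrical Brownian motion. By Pythagoras' theorem in
$L^2(\mu_t)$, the bracket of $(M-W)(\psi)$ has density
$Q_t(\psi_1)+Q_t(\psi_2)$, where
\begin{gather*}
 Q(\varphi)=\sum_\iota d_\iota^2
 +\|\varphi-\Pi^\mu\varphi\|_{L^2(\mu)}^2
 +\|\varphi-\Pi\varphi\|_{L^2(dx)}^2,\\
 d_\iota=\int\varphi e_\iota^\mu\,d\mu-\int\varphi e_\iota\,dx .
\end{gather*}
We estimate $Q(\varphi)$ for $\varphi$ supported in $B(z,\ell)$ with
$|\varphi|_\ell\le1$. The oscillation of $\varphi$ on a unit cell is
$O(1/\ell)$. By \eqref{eq:mass}, the last two terms of $Q(\varphi)$ are at
most $CK(z,\ell)$.

\emph{2. Compare one pair of coefficients.}
Suppose that $\iota$ belongs to a cell $I$ of size $r$ that meets
$B(z,\ell)$, and put $K=K(z,\max(r,\ell))$. We claim that
\begin{equation}\label{eq:coefficient}
 |d_\iota|\le CK^{3/2}\min(r/\ell,\ell/r).
\end{equation}
If $r\ge\ell$, put $\widetilde\varphi=\varphi$, $s=\ell$ and $b=1$.
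If $r<\ell$, both Haar functions have mean zero for their measures. Then
$d_\iota$ is unchanged when $\varphi$ is replaced by
$\widetilde\varphi=(\varphi-\varphi(x_I))\eta_{2r}(\cdot-x_I)$, where $x_I$
is the center of $I$. In this case put $s=2r$ and $b=r/\ell$. In both cases
$\widetilde\varphi$ is supported in a disc of radius $s$ and
$|\widetilde\varphi|_s\le Cb$. It suffices to prove
$|d_\iota|\le CK^{3/2}bs/r$.

Let $P$ be $I$ or one of its halves. Lemma~\ref{lem:det}(iii) with $w=1$
gives
\[
 \bigl|\mu(P)-|P|\bigr|\le CKr,\qquad
 |\nu(\widetilde\varphi\one_P)|\le CKbs .
\]
Suppose first that $r\ge C_0K$, with $C_0$ large. Then $\mu(P)$ lies between
$|P|/2$ and $2|P|$. On each half, $e_\iota$ equals $\pm1/r$, and
$e^\mu_\iota$ is a constant that differs from it by at most $CK/r^2$. Thus
\[
 |d_\iota|\le\frac Cr\,Kbs+\frac{CK}{r^2}\,bs^2\le CKbs/r .
\]
If $r<C_0K$, bound the two coefficients separately by Cauchy--Schwarz and
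\eqref{eq:mass}. This gives $|d_\iota|\le CK^{1/2}bs\le CK^{3/2}bs/r$, and
\eqref{eq:coefficient} is proved.

\emph{3. Sum over the cells.}
The disc $B(z,\ell)$ meets at most $C\max(1,\ell^2/r^2)$ cells of size $r$.
Summing over the sizes, which form a geometric sequence, we get
\[
 Q(\varphi)\le CK(z,\ell)^3\log(2\ell)
       +C\sum_{\ell\le r\le L}(\ell/r)^2K(z,r)^3 .
\]
Lemma~\ref{lem:local}(i) gives $\|Q(\varphi)\|_{p/2}\le Cp^3\log^4(2\ell)$.
Apply this to the two components of $\ell\nabla f$ and use \eqref{eq:bdg}.
\end{proof}

\section{Shear stress and the anisotropy}\label{sec:anisotropy}
This section concerns the Gibbs measure alone. It has two conclusions.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item \textbf{The anisotropy.} Proposition~\ref{prop:anisotropy} gives one
bound that decays with the scale, and one that stays useful for very high
moments.
\item \textbf{The stress in a disc.} Proposition~\ref{prop:stress}
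supplies the cancellation behind the decay.
\end{enumerate}

\subsection{Main results}
\begin{proposition}[Two bounds on the anisotropy]\label{prop:anisotropy}
Let $z\in\Omega_1$, let $\ell\le L$ be dyadic, and let $f\in\cT(z,\ell)$.
Then
\begin{align}
 |\cA(f)|&\le C\ell^{-2}\log(2\ell)\,\cE(z,40\ell),\label{eq:A-energy}\\
 \|\cA(f)\|_p&\le Cp^2\ell^{-1/4}\log^3(2\ell).\label{eq:A-small}
\end{align}
\end{proposition}

\begin{definition}[Short-range stress]
For a symmetric matrix $S$, put $\omega_S(v)=v\cdot Sv/|v|^2$. Given a
dyadic $w\ge2$, define the signed measure $\tau_S$ by
\[
 \tau_S(\varphi)=\offint\varphi(x)\,\omega_S(x-y)\,\eta_w(x-y)\,
       \nu(dx)\,\nu(dy).
\]
The two shear directions are
$S_1=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$S_2=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.
\end{definition}

\begin{proposition}[Shear stress in a disc]\label{prop:stress}
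Let $w\ge2$ be dyadic with $R:=w^3\le L$, and let $z\in\Omega_2$. For
$S\in\{S_1,S_2\}$,
\[
 \|\tau_S(B(z,R))\|_p\le Cp^2\,\frac{R^2}w\,\log^3w .
\]
\end{proposition}

Both proofs use the following observation. Let $\omega$ be smooth away from
the origin and homogeneous of degree zero, and let $|\theta|_w\le C$. If
$2\le w\le\ell$ and $|x-z|\le2\ell$, then
\begin{equation}\label{eq:inner}
 \Bigl|\int_{y\ne x}\theta(y)\,\omega(x-y)\,\eta_w(x-y)\,\nu(dy)\Bigr|
 \le C_\omega K(z,\ell)\log w .
\end{equation}
Indeed, the piece of scale $s\ge2$ is a test function in $y$ with
$|\cdot|_s\le C_\omega$, and the first piece is bounded by \eqref{eq:mass}.
The constant $C_\omega$ depends on six derivatives of $\omega$ on the unit
circle.

\subsection{Reducing the anisotropy to the stress}
\begin{proof}[Proof of Proposition~\ref{prop:anisotropy}]
\emph{1. Remove the far field.}
Write $v=x-y$. Since $g_\ell$ is radial,
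\[
 \frac v{|v|^2}=\frac v{|v|^2}\bigl(1-v\cdot\nabla g_\ell(v)\bigr)
       +\nabla g_\ell(v).
\]
Put $\kappa=k_f\,(1-v\cdot\nabla g_\ell(v))$. Symmetry and
$\nabla g_\ell(0)=0$ give
\begin{equation}\label{eq:A-split}
 \cA(f)=\frac12\offint\kappa\,d\nu\,d\nu
       +\nu(\nabla f\cdot\nabla U_\ell)+\frac1\beta\nu(\Delta f).
\end{equation}
The last two terms are bounded by
$C\ell^{-2}[\nu]_{z,\ell}(1+G(z,\ell))$. The kernel $\kappa$ vanishes
unless $|v|\le\ell$ and $x\in B(z,2\ell)$. From
\begin{equation}\label{eq:taylor}
 k_f(x,y)=\int_0^1\frac{v\cdot\nabla^2f(x-tv)\,v}{|v|^2}\,dt
\end{equation}
we get $|\nabla^j\kappa|\le C\ell^{-2}|v|^{-j}$ for $j\le12$. Apply
Lemma~\ref{lem:det}(ii) to the pieces with $s\le2\ell$, and then
Lemma~\ref{lem:local}(ii). Each piece contributes at most
$C\ell^{-2}\sum_u\cE(u,16s)\le C\ell^{-2}\cE(z,40\ell)$. The last two terms
of \eqref{eq:A-split} obey the same bound. This proves \eqref{eq:A-energy}.
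It also proves \eqref{eq:A-small} for $\ell<16$.

\emph{2. Shorten the range and freeze the Hessian.}
Let $\ell\ge16$, let $w$ be the largest dyadic number with $w^4\le\ell$, and
put $K=K(z,\ell)$. The last two terms of \eqref{eq:A-split} are
$O(K^2\ell^{-2})$. At scale $s$ the sum in Lemma~\ref{lem:det}(ii) has at
most $C(\ell/s)^2$ terms, so the piece $\kappa^{(s)}$ contributes
$O(K^2s^{-2})$. The pieces with $s>w$ therefore contribute $O(K^2w^{-2})$
in total.

In the remaining pieces, replace $\kappa$ by
$\kappa_0=v\cdot\nabla^2f(x)v/|v|^2$. By \eqref{eq:taylor},
\[
 |\nabla^j(\kappa-\kappa_0)|\le C\ell^{-3}|v|^{1-j},
 \qquad j\le12,\quad|v|\le\ell .
\]
The replacement costs at most
$C\sum_ss\ell^{-3}(\ell/s)^2K^2\le CK^2/\ell$.

Now write $\nabla^2f=\frac12\Delta f\,\mathrm{Id}+a_1S_1+a_2S_2$. The trace
part produces one half of
\[
 \iint\Delta f(x)\,\eta_w(x-y)\,d\nu\,d\nu-\mu(\Delta f),
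\]
where the second term removes the diagonal. The first term is $O(K^2w^{-2})$
by Lemma~\ref{lem:det}(i), and $\mu(\Delta f)=\nu(\Delta f)=O(K\ell^{-2})$.
Hence
\begin{equation}\label{eq:A-stress}
 2\cA(f)=\tau_{S_1}(a_1)+\tau_{S_2}(a_2)+O(K^2w^{-2}).
\end{equation}

\emph{3. Average over discs.}
Let $(a,S)$ be one of the two pairs, and put $R=w^3\le\ell/w$. Let
$\overline a$ be the average of $a$ over discs of radius $R$. The function
$a-\overline a$ is supported in $B(z,2\ell)$ and bounded by $CR\ell^{-3}$.
By \eqref{eq:mass} and \eqref{eq:inner},
$|\tau_S|(B(z,2\ell))\le CK^2\ell^2\log w$. Therefore
\[
 \tau_S(a)=\frac1{\pi R^2}\int a(u)\,\tau_S(B(u,R))\,du
       +O\Bigl(\frac{K^2\log w}w\Bigr).
\]
The function $a$ is supported in $\Omega_2$ and $\int|a|\le C$.
Proposition~\ref{prop:stress} and Lemma~\ref{lem:local}(i) give
$\|\tau_S(a)\|_p\le Cp^2w^{-1}\log^3(2\ell)$. With \eqref{eq:A-stress},
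this proves \eqref{eq:A-small}.
\end{proof}

\subsection{A quarter turn of an ellipse}\label{sec:turn}
Cutting the configuration along a curve can leave a line of charge on each
side. Our a priori bounds allow the energy of such lines to be as large as
the area, which would hide the effect of the shear. We avoid this by moving
each particle with a probability that falls smoothly from one to zero
across a layer of width $w$.

\begin{proof}[Proof of Proposition~\ref{prop:stress}]
Put $K=K(z,R)$. Since $\tau_{-S}=-\tau_S$, it is enough to bound
$\tau_S(B(z,R))$ from above for $S\in\{\pm S_1,\pm S_2\}$. Note that
$Rw=R^2/w^2=w^4$ and $Rw^2=R^2/w=w^5$.

\emph{1. Define the move.}
Let $O$ be the rotation by $\pi/2$ and put $\Lambda=e^{S/(2w)}$. Since
$OS=-SO$, the matrix
\[
 T=\Lambda^{-1}O\Lambda=Oe^{S/w}
\]
satisfies $\det T=1$, $\det(\mathrm{Id}-T)=2$ and
$|\Lambda Tv|=|\Lambda v|$. Since $S^2=\mathrm{Id}$,
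\begin{equation}\label{eq:stretch}
 \log\frac{|Tv|}{|v|}
 =\frac12\log\Bigl(\cosh\frac2w+\omega_S(v)\sinh\frac2w\Bigr)
 =\frac{\omega_S(v)}w+\frac{\omega'(v)}{w^2}.
\end{equation}
Here $\omega'$ is homogeneous of degree zero, and its derivatives on the
unit circle are bounded uniformly in $w$.

Fix a smooth $\vartheta:\R\to[0,1]$ equal to one on $(-\infty,0]$ and to
zero on $[1,\infty)$. For a center $o\in B(z,1)$, define
\begin{gather*}
 T_ox=o+T(x-o),\qquad
 \theta(x)=\vartheta\Bigl(\frac{|\Lambda(x-o)|-R}w\Bigr),\\
 \Gamma_o=\{x:R\le|\Lambda(x-o)|\le R+w\}.
\end{gather*}
The function $\theta$ is supported in $B(z,2R)$ and satisfies
$|\theta|_w\le C$ and $\theta\circ T_o=\theta$. It is identically zero or
identically one on every disc that misses the layer $\Gamma_o$.

Consider the Markov kernel that sends $x$ to $T_ox$ with probability
$\theta(x)$ and leaves it in place otherwise. It preserves Lebesgue measure
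and $\one_\Sigma\,dx$. Apply it independently to each particle, and call
the result $X'$. Invariance of Lebesgue measure on $(\R^2)^N$ gives
$\E e^{-\beta(H(X')-H(X))}=1$. Put
\[
 \cD_o=\E[H(X')\mid X]-H(X),\qquad
 \overline\cD=\frac1\pi\int_{B(z,1)}\cD_o\,do .
\]
Two applications of Jensen's inequality show that
$\E e^{-\beta\overline\cD}\le1$. Hence
\begin{equation}\label{eq:minimal}
 \|\max(-\overline\cD,0)\|_p\le Cp .
\end{equation}

Up to a constant and a one-body term that vanishes on $\Sigma$, the energy
$H$ equals $-\frac12\offint\log|x-y|\,d\nu\,d\nu$. Distinct particles move
independently, and the background is invariant. Therefore
$\cD_o=-\frac12I_o-J_o$, where
\begin{align*}
 I_o&=\offint\theta(x)\theta(y)\log\frac{|T(x-y)|}{|x-y|}\,
       \nu(dx)\,\nu(dy),\\
 J_o&=\offint\theta(x)(1-\theta(y))\log\frac{|T_ox-y|}{|x-y|}\,
       \nu(dx)\,\nu(dy).
\end{align*}

Let $\lambda=\theta\nu$, let $\lambda'$ be its image under $T_o$, and let
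$\lambda''=(1-\theta)\nu$. Apply Lemma~\ref{lem:det}(iii) with $P$ the
inner ellipse, and use that $T_o$ distorts distances by a factor less than
two. For $|u-z|\le40R$ and $1\le s\le32R$, this gives
\begin{equation}\label{eq:layer}
 [\lambda]_{u,s}+[\lambda']_{u,s}+[\lambda'']_{u,s}\le CK(1+s/w).
\end{equation}
For $s\le16R$, the number of $u\in s\mathbb Z^2$ for which $B(u,2s)$ meets
$\Gamma_o$ is at most $CR(w+s)/s^2$.

\emph{2. The inner energy measures the stress.}
Let $\omega$ be $\omega_S$ or $\omega'$, and split $\omega(x-y)$ into pieces
in $\offint\omega\,d\lambda\,d\lambda$. Only $s\le16R$ occurs. For $s>w$,
apply Lemma~\ref{lem:det}(i). Use \eqref{eq:layer} on the discs that meet
$\Gamma_o$, and $[\lambda]_{u,2s}\le K$ on the others. These pieces
contribute at most
\[
 CK^2\sum_{w<s\le16R}\Bigl(\frac{R^2}{s^2}+\frac Rs\,\frac{s^2}{w^2}\Bigr)
 \le CK^2w^4 .
\]
The other pieces add up to
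\[
 \int\theta(x)\Bigl[\int_{y\ne x}\theta(y)\,\omega(x-y)\,\eta_w(x-y)\,
       \nu(dy)\Bigr]\nu(dx).
\]
For $\omega=\omega'$ this is $O(K^2R^2\log w)$, by \eqref{eq:mass} and
\eqref{eq:inner}. For $\omega=\omega_S$, compare it with $\tau_S(B(z,R))$.
Since $\|\Lambda-\mathrm{Id}\|\le C/w$, the two integrands in $x$ agree
unless $x\in B(z,2R)$ and $\bigl||x-z|-R\bigr|\le Cw^2$. This set has
$|\nu|$-measure at most $CKRw^2$, and both integrands are $O(K\log w)$ on
it. By \eqref{eq:stretch}, we conclude that
\begin{equation}\label{eq:I}
 \bigl|wI_o-\tau_S(B(z,R))\bigr|\le CK^2w^5\log w .
\end{equation}

\emph{3. The smooth part of the cross energy.}
Write $\log|\cdot|=g_1-\gamma$, where $\gamma\ge0$ is integrable and
supported in the unit disc. Consider the contribution of $g_1$ to $J_o$.
Restoring the diagonal changes it by at most
$C\mu(\Gamma_o)\log R\le CKw^4\log w$, and turns it into
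\[
 \iint g_1(x-y)\,(\lambda'-\lambda)(dx)\,\lambda''(dy).
\]
Expand $g_1=g_R+\sum_{2\le s\le R}(g_{s/2}-g_s)$ over dyadic $s$, and apply
Lemma~\ref{lem:det}(i) to each term of the sum. On a disc that misses
$\Gamma_o$, either $\lambda''$ vanishes or both $\lambda$ and $\lambda'$
vanish. By \eqref{eq:layer}, the sum contributes at most
\[
 CK^2\sum_{2\le s\le R}\frac{R(w+s)}{s^2}\Bigl(1+\frac sw\Bigr)^2
 \le CK^2\Bigl(Rw+\frac{R^2}{w^2}\Bigr)\le CK^2w^4 .
\]
The term $g_R$ contributes $(\lambda'-\lambda)(V)$, where
$V=g_R*\lambda''=U_R-g_R*\lambda$. On $B(z,4R)$ and for $1\le j\le6$,
\[
 R^j|\nabla^jV|\le G(z,R)+C[\lambda]_{z,4R}\le CKR/w .
\]
The measure $\lambda'-\lambda$ has mass zero and is supported in $B(z,2R)$.
We may thus replace $V$ by $(V-V(z))\eta_{4R}(\cdot-z)$. Then
\eqref{eq:layer} bounds this contribution by $CK^2R^2/w^2=CK^2w^4$.

\emph{4. Close pairs.}
The contribution of $\gamma$ to $J_o$ is
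\[
 \offint\theta(x)(1-\theta(y))\bigl[\gamma(x-y)-\gamma(T_ox-y)\bigr]
       \nu(dx)\,\nu(dy).
\]
Both parts vanish unless $y$ is within distance two of $\Gamma_z$. A
neighborhood of $\Gamma_z$ of bounded width has $|\nu|$-measure at most
$CKRw$. In the part with $\gamma(x-y)$, the particle--particle and
background--background terms are nonnegative, and the mixed terms are at
least $-CKRw$.

For the other part we average over the center. Since
$T_ox=Tx+(\mathrm{Id}-T)o$ and $\det(\mathrm{Id}-T)=2$,
\[
 \int_{B(z,1)}\gamma(T_ox-y)\,do\le C\one_{\{|T_zx-y|\le4\}} .
\]
For each $y$, the points $x$ allowed here have $|\nu|$-measure at most $CK$.
The average of this part is therefore $O(K^2Rw)$. Together with step~3,
\begin{equation}\label{eq:J}
 \frac1\pi\int_{B(z,1)}J_o\,do\ge-CK^2w^4\log w .
\end{equation}

\emph{5. Combine the estimates.}
Insert $I_o=-2\cD_o-2J_o$ in \eqref{eq:I}, average over $o$, and use
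\eqref{eq:J}. We obtain
\[
 \tau_S(B(z,R))\le-2w\overline\cD+CK^2w^5\log w .
\]
The proposition follows from \eqref{eq:minimal} and
Lemma~\ref{lem:local}(i).
\end{proof}

\section{Summing the scales and proving the main results}
\subsection{The free field and the mesoscopic bounds}
With $W$ from Proposition~\ref{prop:noise}, put
\[
 \zeta(\psi)=\sqrt{2/\beta}\int_{-\infty}^0e^{2\pi t}\,dW_t(\psi).
\]
This is a vector white noise with variance
$(2\pi\beta)^{-1}\int|\psi|^2$. Let $\sigma_N$ be the uniform probability
measure on $\partial\Sigma$. For smooth $\varphi$ supported in $\Sigma$,
define
\[
 \Phi(\varphi)=\zeta\Bigl(\nabla\log|\cdot|*
       \bigl(\varphi-\sigma_N\textstyle\int\varphi\bigr)\Bigr).
\]
The charge in brackets is neutral and has finite energy, so its field is
square integrable. Moreover $\log|\cdot|*\sigma_N=\log\varrho_N$ on
$\Sigma$. Integration by parts shows that $\Phi$ has covariance
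\eqref{eq:gff}. This is the coupling in Theorems~\ref{thm:main}(i)
and~\ref{thm:scales}. For $f$ supported in the interior of $\Sigma$, it
satisfies $\Phi(\Delta f)=2\pi\zeta(\nabla f)$.

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
For (i), we may round $\ell$ up to a dyadic number. Subtract
$\zeta(\nabla f)$ from \eqref{eq:relax}. By stationarity,
\eqref{eq:A-small} and Proposition~\ref{prop:noise},
\[
 \|\nu(f)-\zeta(\nabla f)\|_p\le Cp^2\ell^{-1/4}\log^3(2\ell)
 \le Cp^2\ell^{-1/5}.
\]

For (ii), the Gaussian variables $L^j\nabla^j\Phi_L(z)$, $0\le j\le3$, have
bounded variances on $\Omega$. The bound on $h$ follows from the Sobolev
embedding and Lemma~\ref{lem:local}(i). Put $Z=U_\ell-\Phi_\ell-h$. Then
\[
 Z(z)=\nu(f)-\zeta(\nabla f),\qquad f=(g_\ell-g_L)(z-\cdot).
\]
Expand $f$ along the chain from $\ell$ to $L$. Part (i) and
\eqref{eq:block} give
\begin{equation}\label{eq:pointwise}
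 \|Z(z)\|_p+\ell\|\nabla Z(z)\|_p\le Cp^2\ell^{-1/5},\qquad z\in\Omega_1.
\end{equation}
Let $q=p+\log N\ge4$. The embedding $W^{1,4}\subset L^\infty$ shows that
$\|\sup_{B(z,\ell)}|Z|\|_q\le Cq^2\ell^{-1/5}$ for $z\in\Omega$. At most
$CN$ such discs cover $\Omega$, and $(CN)^{1/q}\le C$. This proves (ii).
\end{proof}

\subsection{Descending to the interparticle distance}
Adding separate bounds for the dyadic scales below $p^{10}$ would lose a
factor $\sqrt{\log p}$. The next lemma avoids this loss.

\begin{lemma}[Small scales]\label{lem:small}
If $z\in\Omega$ and $\ell\le\min(L,2p^{10})$ is dyadic, then
\[
 \|U_1(z)-U_\ell(z)\|_p\le C\sqrt{p\log p}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Let $r$ be the smaller of $\ell$ and the least dyadic number that is at
least $\sqrt p$.

\emph{Scales below $r$.}
The function $f=(g_1-g_r)(z-\cdot)$ is supported in $B(z,r)$ and satisfies
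$|\nabla f(x)|\le C/(1+|x-z|)$. Write
$2\pi\nu(f)=-\int\nabla f\cdot\nabla U$, and apply
Lemma~\ref{lem:local}(ii) on unit discs centered at lattice points. By
Cauchy--Schwarz,
\[
 |\nu(f)|\le C\sum_{u\in\mathbb Z^2\cap B(z,r+1)}
       \frac{\cE(u,4)^{1/2}}{1+|u-z|}
 \le C\bigl(\log(2r)\,\cE(z,6r)\bigr)^{1/2}.
\]
Since $r^2\le4p$, Proposition~\ref{prop:inputs}(i) bounds the $L^p$ norm by
$C\sqrt{p\log p}$.

\emph{Scales between $r$ and $\ell$.}
We may assume that $r<\ell$, so $r^2\ge p$. For $s\ge r$ we then have
$\|\cE(z,40s)\|_p\le Cs^2$. Apply \eqref{eq:relax} to
$f=(g_r-g_\ell)(z-\cdot)$. The functional $\cA$ is linear, so
\eqref{eq:block} and \eqref{eq:A-energy} give
\[
 \|\cA(f)\|_p\le C\sum_{r<s\le\ell}\log(2s)\le C\log^2p,
\]
where $s$ is dyadic. Also $|\nabla f(x)|\le C/(r+|x-z|)$. By
Lemma~\ref{lem:local}(ii), the bracket density of $M(\nabla f)$ satisfies
\[
 \|\mu(|\nabla f|^2)\|_{p/2}
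 \le C\sum_{r\le s\le\ell}s^{-2}\|\mu(B(z,s))\|_p\le C\log p .
\]
Now \eqref{eq:bdg} gives
$\|\nu(f)\|_p\le C\log^2p+C\sqrt{p\log p}\le C\sqrt{p\log p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $\ell$ be the smaller of $L$ and the least dyadic number that is at
least $p^{10}$. Then $\|(U_\ell-\Phi_\ell-h)(z)\|_p\le C$ for $z\in\Omega$.
Indeed, this function vanishes if $\ell=L$, and otherwise
\eqref{eq:pointwise} applies. The Gaussian variable
$\Phi_1(z)-\Phi_\ell(z)$ has variance at most $C\log p$. With
Lemma~\ref{lem:small}, we get
\begin{equation}\label{eq:unit}
 \|(U_1-\Phi_1-h)(z)\|_p\le C\sqrt{p\log p},\qquad z\in\Omega .
\end{equation}
Since $\|h(z)\|_p\le Cp$, the exponential moment bound follows.

Choose a set $\mathcal N\subset\Omega$ of at most $CN$ points whose unit
discs cover $\Omega$. For $u\in\mathcal N$, Lemma~\ref{lem:local}(ii) gives
$\sup_{B(u,1)}|\nabla U_1|\le C\cE(u,8)^{1/2}$, which has $L^p$ norm at most
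$C\sqrt p$. The same moment bound holds for
$\sup_{B(u,1)}|\nabla\Phi_1|$, because $\nabla\Phi_1$ is a smooth stationary
Gaussian field whose covariance does not depend on $N$. Take $p=\log N$ in
these bounds and in \eqref{eq:unit}. Taking the maximum over $\mathcal N$
costs a factor $(CN)^{1/p}\le C$. Finally $\E\sup_\Omega|h|\le C$, and the
uniform bound follows.
\end{proof}

\subsection{No coupling does better}
\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Put $r=(\log N)^{1/4}$. The function $U+\frac\pi2|\cdot|^2$ is subharmonic
in $\Sigma$. Whenever $B(z,r)\subset\Omega$, it follows that
\[
 U_1(z)-U_1*\chi_r(z)\le\tfrac\pi2r^2 .
\]
Set $Y(z)=\Phi_1(z)-\Phi_1*\chi_r(z)$. Under any coupling,
\begin{equation}\label{eq:obstruction}
 Y(z)\le\tfrac\pi2\sqrt{\log N}+2\sup_\Omega|U_1-\Phi_1| .
\end{equation}
By \eqref{eq:gff}, $Y(z)$ is centered Gaussian with variance
$\beta^{-1}\log r+O(1)$. The function $\chi_1-\chi_1*\chi_r$ is radial and
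has integral zero, so its logarithmic potential vanishes outside
$B(0,r+1)$. Hence the values of $Y$ at points more than $2(r+1)$ apart are
independent. We can choose at least $N/\log N$ such points with
$B(z,r)\subset\Omega$. With probability tending to one, the largest of
these values is at least
\[
 (1-o(1))\Bigl(2\log N\cdot\frac{\log\log N}{4\beta}\Bigr)^{1/2}.
\]
Inserting this in \eqref{eq:obstruction} proves the claim.
\end{proof}

\subsection{Extreme values}
We use the following theorem of Acosta~\cite{Acosta}. Let $Y_n$ be
continuous centered Gaussian fields on a fixed square. Suppose that
\[
 \E Y_n(x)Y_n(y)=-\log\max(|x-y|,1/n)+O(1),
\]
and that $\E(Y_n(x)-Y_n(y))^2\le Cn|x-y|$ for $|x-y|\le1/n$. Then
$\max Y_n-2\log n+\frac34\log\log n$ is tight.

\begin{proof}[Proof of Corollary~\ref{cor:extremes}]
For (i), put $f_z=f((\cdot-z)/\ell)$. Theorem~\ref{thm:scales}(i) applies
to fixed multiples of $f_z$ and of $\ell\nabla_zf_z$. The argument after
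\eqref{eq:pointwise} gives
\[
 \E\sup_{z\in\Omega}|\nu(f_z)-\zeta(\nabla f_z)|
 \le C_f(\log N)^2\ell^{-1/5}\longrightarrow0 .
\]
The field $y\mapsto\zeta(\nabla f_{\ell y})$ is smooth, stationary and
Gaussian, and its law does not depend on $\ell$. It has variance
$\sigma^2=(2\pi\beta)^{-1}\int|\nabla f|^2$ and a finite range of
dependence. Its maximum over a disc of radius $(1-\delta)n$ is
$(2\sigma+o_{\mathbb P}(1))\sqrt{\log n}$. Here the lower bound uses $cn^2$
independent values, and the upper bound uses Gaussian concentration on
each of $Cn^2$ unit squares. This proves (i).

By \eqref{eq:gff}, the fields $Y_n(x)=\sqrt\beta\,\Phi_\ell(\varrho_Nx)$
satisfy Acosta's hypotheses on every closed square in the open unit disc.
The disc $\varrho_N^{-1}\Omega$ contains one such square and is covered by
finitely many. Thus (ii) holds for $\Phi_\ell$, and
Theorem~\ref{thm:scales}(ii) transfers it to $U_\ell$.

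The same Gaussian statement with $\ell=1$ shows that the maxima of
$\sqrt\beta\,\Phi_1$ over $\Omega$ and over $\frac12\Omega$ are both
$\log N+O_{\mathbb P}(\log\log N)$. Averaging and subharmonicity give
\[
 \max_{\frac12\Omega}U_1\le\max_\Omega U\le\max_\Omega U_1+\tfrac\pi2 .
\]
Part (iii) now follows from Theorem~\ref{thm:main}(i).
\end{proof}

\end{document}
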